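# No superdiffusion in the Anderson model

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the Anderson model on $\mathbb Z^d$ with uniformly distributed potential, in every dimension and at every nonzero disorder, we prove that the mean square displacement is $O(t^{1+\varepsilon})$ for every $\varepsilon>0$. For an arbitrary bounded nonconstant single-site law, we prove that it is $o(t^2)$, so that the Drude weight vanishes.

## 1. Results

Let $H=\Delta+V$ on $\ell^2(\mathbb Z^d)$, where $(\Delta f)(x)=\sum_{y\sim x}f(y)$ and the $V_x$ are i.i.d. Put
$$R(t)=\mathbb E\sum_x|x|^2\,|e^{-itH}(x,0)|^2 .$$
The quantum diffusion conjecture [S2, Problem 3] predicts linear growth for $d\ge3$ at weak disorder. The general upper bound is $R(t)\le Ct^2$. The best improvements known to me are the following.

- $R$ is bounded when the whole spectrum is dynamically localized, as for $d=1$ or at strong disorder (see [St]).
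- Pure point spectrum gives $o(t^2)$ [S1], but in general no power saving [DJLS]. A recent preprint [O2] proves pure point spectrum for $d=2$ and the uniform law.
- At small disorder $\lambda$, diffusion is known up to times $\lambda^{-2-\kappa}$ for some $\kappa>0$ [ESY, BDH].

For $d\ge3$ and weak uniform disorder, the preprint [O1] proves the existence of absolutely continuous spectrum and leaves diffusion open. In that regime I know of no earlier proof even of $R(t)=o(t^2)$. That statement is equivalent to the absence of a zero-frequency atom in the conductivity measure, which Klein and Müller [KM] left open. On a tree, absolutely continuous spectrum does produce ballistic motion [AW].

**Theorem 1.** *Suppose $V_0$ has a density $\rho$ that is Lipschitz and strictly positive on an interval $[a,b]$ and vanishes outside it. Let $d\ge1$ and $\varepsilon>0$.*

*(a) For every compact $I\subset(a-2d,b+2d)$ there is $C$ such that*
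$$\eta^2\sum_x|x|^2\,\mathbb E|(H-E-i\eta)^{-1}(x,0)|^2\le C\eta^{-\varepsilon}\qquad(E\in I,\ 0<\eta\le1).$$

*(b) $R(t)\le Ct^{1+\varepsilon}$ for all $t\ge1$. The same bound holds almost surely without the expectation, with a random constant.*

**Theorem 2.** *If $V_0$ is bounded and not almost surely constant, then $R(t)=o(t^2)$ in every dimension.*

Theorem 1 gives the conjectured exponent as an upper bound, at fixed disorder and for all times. I do not remove the $\varepsilon$ or prove a matching lower bound. Theorem 2 answers the question about the atom, and also covers Bernoulli potentials.

**Method.** Cornean, Gianesello and Zagrebnov [CGZ] show that a long-time current does not depend on how the system is switched on or where the current is measured. Finite-rank changes are absorbed by wave operators, and the current is given by a Landauer formula for a unitary scattering matrix.

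For Theorem 2, we apply their argument to the resampling of one potential, in both time directions. For Theorem 1, we attach a lead to every site, and the Landauer conductivity then controls $R(t)$ however the leads are weighted. We concentrate the weights on rare resonant traps, where unitarity makes the conductivity almost monotone in the scale.

The sign in Lemma 7 is an infinitesimal version of the single-port comparison in [O2]. The use of rare resonant cells also comes from that paper, which treats $d=2$ at fixed energy and asserts no dynamical bound. No result of [O1, O2] is used below.

**Notation.** $X$ is multiplication by $x_1$, and $\|f\|_A$ is the $\ell^2(A)$ norm. On bounded translation-covariant random operators, $\tau(F)=\mathbb E F_{00}$ is a trace, and $\|F\|_\tau^2=\tau(F^*F)$. Thus $R(t)=d\,\|[X,e^{-itH}]\|_\tau^2$. The symbol $\mathbb E_x$ denotes averaging over $V_x$ alone. Sections 2–6 prove Theorem 1.

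## 2. Absorbing media

Fix $E\in(a-2d,b+2d)$. A *medium* is an operator $K=\Delta+U-E$ with $U$ bounded and $\sup\operatorname{Im}U<0$. We write $U=V-i\Gamma$, where $0<\Gamma\le1$ and, unless stated otherwise, $V_x\in[a,b]$. The inverse $G=K^{-1}$ is symmetric and satisfies Ward's identity
$$G^*|\operatorname{Im}U|\,G=\operatorname{Im}G.\tag{1}$$
As a function of $v=V_x$,
$$G=G^{(x)}+g\,\psi\psi^T,\qquad g=G_{xx}=\frac1{v-\Sigma_x},\qquad\operatorname{Im}\Sigma_x>0.\tag{2}$$
Here $G^{(x)}$ is the inverse with site $x$ deleted, $\psi_x=1$, and $G^{(x)},\psi,\Sigma_x$ do not depend on $v$.

For a *source* $s\in\mathbb Z^d$ let $u=G\delta_s$. *Grounding* $x$ means setting $V_x=-i$. Grounded quantities carry a tilde, and we put
$$n_x=|\tilde u_x|^2=|\psi_s|^2/|\Sigma_x+i|^2\qquad(x\text{ grounded}).$$
By (1) and (2),
$$n_x\le C|u_x|^2,\qquad|\tilde G_{xx}|\le1,\qquad|\tilde G_{xy}|^2\le\operatorname{Im}\tilde G_{yy}.\tag{3}$$
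The function $(v-\Sigma_x)u_y$ is affine in $v$, and $|v-\Sigma_x|\le C|\Sigma_x+i|$. So if the density of $V_x$ is bounded below on a fixed interval, then
$$|\tilde u_y|^2\le C\,\mathbb E_x|u_y|^2\quad\text{for all }y.\tag{4}$$

If $V_x,V_y$ are independent with densities at most $m$, then
$$\mathbb E_y\operatorname{Im}G_{yy}\le\pi m,\qquad\mathbb P(|G_{yy}|>t)\le2m/t,\qquad\mathbb P(|G_{xy}|>t)\le(8m/t)^{1/2}.\tag{5}$$
The first two bounds follow from (2). For the third, resample $V_y$ and use $G_{xx}-G'_{xx}=(V'_y-V_y)G_{xy}G'_{xy}$. With Jensen's inequality this gives
$$\mathbb P(|G_{xy}|>t)^2\le\mathbb P(|V_y'-V_y|<2/t)+2\,\mathbb P(|G_{xx}|>t).$$

Let $\mathcal C=\{e_1,\,2e_1,\,e_1\pm e_j\ (j\ge2)\}$. The equation $Ku=\delta_s$ at $x+e_1$ gives
$$|u_x|\le C\sum_{e\in\mathcal C}|u_{x+e}|+\delta_{s,x+e_1}.\tag{6}$$

**Lemma 3.** *(a) Let $x\sim y$, and let $Q$ consist of $x,y$ and their neighbours. Suppose the $V_z$, $z\in Q$, are independent with densities at most $m$, and all else is fixed. Then*
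$$\mathbb P(|u_y|>t|u_x|)\le Cm\,t^{-1/(4d)}.$$

*(b) Let $K'$ be a medium equal to $K$ outside a finite set $A\ni0$, with $|U-U'|\le C$. Ground $0$ in $K$. Then for $0<\ell\le1$,*
$$n_0\le2\ell\|\tilde u\|_A^2+C\ell^{-1}\|u'\|_A^2 .$$

*Proof.* (a) By the Schur complement on $Q$ and Cramer's rule, $u_z=p_z(V)/\det(V)$, where $p_z$ and $\det$ are affine in each of the $4d$ variables. Let $\|p\|$ be the largest modulus of a coefficient of $p$.

Take $V\in\{-iN,-2iN\}^Q$, with $N$ a large constant. By (1), all entries of $G$ on $Q\times Q$ have modulus at most $1/N$. The equation at $y$ then gives $|G_{yy}|\ge1/(4N)$ and $|G_{yz}|\le CN^{-2}$ for $z\in Q\setminus\{y\}$. The equation at $x$ now gives $|G_{xy}|\ge cN^{-2}$.

Let $V'$ be the point of this grid that differs from $V$ only at $y$. Then
$$u'_x-u_x=(V_y-V_y')G'_{xy}u_y,\qquad\Big|\frac{\det(V)}{\det(V')}\Big|=|1+(V_y-V'_y)G'_{yy}|\le2 .$$
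Hence $|p_y(V)|\le C\|p_x\|$ on the grid. The values on the grid determine $p_y$, so $\|p_y\|\le C\|p_x\|$.

For one variable, $\mathbb P(|\alpha V_z+\beta|<\delta\max(|\alpha|,|\beta|))\le Cm\delta$. Induction on the number of variables gives $\mathbb P(|p_x|<\delta^{4d}\|p_x\|)\le Cm\delta$, which proves (a).

(b) Let $\hat K=\tilde K-i\ell1_A$. By (1), $\ell\|\hat G\delta_0\|_A^2\le\operatorname{Im}\hat G_{00}\le1$. The resolvent identity gives $|\tilde u_0-\hat u_0|\le\ell^{1/2}\|\tilde u\|_A$ and $|\hat u_0-u_0'|\le C\ell^{-1/2}\|u'\|_A$. ∎

## 3. Traps

The trap is a separable bound state in the continuum, in the spirit of von Neumann and Wigner.

**Lemma 4.** *There are a potential $V^*$ with values in a compact subset of $(a,b)$, and numbers $\kappa_j\in(0,1)$, with the following properties. The operator $H^*=\Delta+V^*$ has a real eigenfunction $\varphi$ with eigenvalue $E$ such that*
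$$\varphi_0=1,\qquad|\varphi_x|\asymp e^{-|x|_\kappa},\qquad|x|_\kappa:=\sum_j\kappa_j|x_j| .$$
*Every $f$ supported in $\{|x|\le r\}$, $r\ge2$, satisfies*
$$\|f\|\le r^C\big(|f_0|+\|(H^*-E)f\|\big).\tag{7}$$
*All constants are locally uniform in $E$.*

*Proof.* **One dimension.** Choose $\alpha=2\pi l/N$, with $N$ odd, such that $E-2d\cos\alpha\in(a,b)$. The periodic sequence $\cos\alpha n$ has no zeros. Put
$$\phi(n)=e^{-\kappa|n|}\cos\alpha n,\qquad W(n)=2\cos\alpha-\frac{\phi(n+1)+\phi(n-1)}{\phi(n)}.$$
Then $W$ is even, it is $N$-periodic for $n\ge1$, and $\|W\|_\infty\to0$ as $\kappa\to0$. Fix a small $\kappa>0$, and let $h_t=\Delta+W+t1_{\{0\}}$ on $\ell^2(\mathbb Z)$.

The energy $2\cos\alpha$ has Floquet multiplier $e^{-\kappa N}$, so it is an isolated eigenvalue of $h_0$. For small $t$ it continues to an eigenvalue $e(t)$ with $e'(t)>0$. On each half-line the eigenfunction is a decaying Floquet solution. By continuity it has no zeros, so its modulus is comparable to $e^{-\kappa(t)|n|}$.

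The half-line Weyl functions solve quadratic equations, so the Green functions of $h_t$ are algebraic. Hence the spectral measures of the cyclic pair $\delta_0,\delta_1$ consist of finitely many atoms and a density with finitely many integrable power singularities. On the bands, transfer matrices grow at most linearly. The continuous part of the spectral measure of $\delta_n$ therefore gives each interval $J$ mass at most $C(1+n^2)|J|^c$.

**Removing degeneracies.** Let $\mathcal D(t)$ be the finite set of eigenvalues of $h_t-e(t)$. For fixed $\beta\ne0$, we claim that $\beta\notin\mathcal D(t)$ for almost every small $t$.

An eigenfunction vanishing at $0$ is also an eigenfunction of $h_0$, and this accounts for only finitely many $t$. For any other $t\ne0$ with $\beta\in\mathcal D(t)$, the function $F(z)=(h_0-z)^{-1}(0,0)$ has nontangential limit $-1/t$ at both $e(t)$ and $e(t)+\beta$. If this happened on a set of positive measure, Privalov's uniqueness theorem would give $F(z+\beta)\equiv F(z)$. That is impossible, because $F\not\equiv0$ and $F(z)\to0$ at infinity.

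We can thus choose small $t_1,\dots,t_d$ successively so that $\sum\beta_j=0$, with $\beta_j\in\mathcal D(t_j)$, forces every $\beta_j=0$.

**The product.** Let $H^*$ be the sum of the $h_{t_j}$, acting in the separate coordinates, plus the constant $E-\sum e(t_j)$. Nearby energies require only a change of this constant. The operator has finitely many eigenvalues, and $E$ is simple, with product eigenfunction $\varphi$.

The spectral measure of $\delta_x$ is a convolution, so its continuous part gives $J$ mass at most $C(1+|x|^2)|J|^c$. Let $f_\perp$ be the part of $f$ orthogonal to $\varphi$. Splitting the spectrum at a small distance $\delta$ from $E$ gives
$$\|f_\perp\|\le\delta^{-1}\|(H^*-E)f\|+(Cr^{d+2}\delta^c)^{1/2}\|f\|.$$
Also $\|f\|\le C(|f_0|+\|f_\perp\|)$. Taking $\delta$ to be a large negative power of $r$ proves (7). ∎

Let $L$ be large, and set
$$k=L^{1/3},\qquad q=L^{-6d},\qquad\Lambda=\{|x|_\kappa\le L\}.$$
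Let $B$ be the set of sites at graph distance 1 or 2 from $\Lambda$. Let $D=\Lambda\cup B$, and let $D_1$ be the set of sites at distance at most 3 from $\Lambda$. From now on $C,c$ are independent of $L$, while $C_L$ may depend on $L$.

Choose a probability density $\rho_*$ with
$$(1-q)\rho_*\le(1-q/2)\rho,\qquad\|\rho_*\|_{C^2(\mathbb R)}\le Cq^{-2},\qquad\rho_*\ge c\text{ on }[a+q,b-q].$$
To obtain it, mollify $(\rho-Cq')1_{[a+q',b-q']}$ on the scale $q'=cq$ and normalize.

For $y\in B\cup\{0\}$ put $\rho_y=\rho_*$. For $y\in\Lambda\setminus\{0\}$ let $\rho_y$ be uniform on the interval with centre $V_y^*$ and radius $e^{|y|_\kappa-L-k}$.

**Lemma 5.** *Let two media $K,K'$ agree outside $D$ and have potentials bounded by $C$ on $B$. If $s\notin D$ and $x\in D$, then*
$$|u_x|\le C(1+\|G\delta_x\|_B)\,\|u'\|_B .$$

*Proof.* Let $v$ be $u'$ restricted to the sites at distance at least 2 from $\Lambda$. Then $Kv=\delta_s+f$, where $f$ is supported in $B$ and $\|f\|\le C\|u'\|_B$. Hence $u=v-Gf$. ∎

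The next lemma says that the grounded centre of a trap receives almost nothing, whereas the resonant centre detects the whole field on $B$.

**Lemma 6.** *Let $s\notin D_1$ and $\Gamma\le e^{-2L}$. Let the $V_y$, $y\in D_1$, be independent, with densities $\rho_y$ on $D$ and densities at most $e^k$ on $D_1\setminus D$. Fix all else, and let tildes refer to grounding $0$. For large $L$:*

*(a) $n_0\le L^Ce^{-2L}\,\mathbb E_0\|u\|_B^2$.*

*(b) With probability at least $1-e^{-ck}$, we have $\|\tilde u\|_B^2\le e^{Ck^2}\,\mathbb E|u_0|^2$.*

*Proof.* On $\Lambda\setminus\{0\}$ we have $|U-V^*|\le2e^{-k}$. Apply (7) to the restriction of an arbitrary $f$ to the sites within distance 1 of $\Lambda$, and absorb this small perturbation. The result is
$$\|f\|_D\le L^C\big(|f_0|+\|f\|_B+\|\tilde Kf\|_D\big).\tag{8}$$
With $\zeta_0=-i-V_0^*$, the choice of the $\rho_y$ gives
$$\tilde K(1_\Lambda\varphi)=\zeta_0\delta_0+r,\qquad\operatorname{supp}r\subset D,\qquad\|r\|\le L^Ce^{-L},\qquad\|\operatorname{Im}r\|\le Ce^{-2L}.\tag{9}$$

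(a) Pairing (9) bilinearly with $\tilde u$ gives $\zeta_0\tilde u_0=-r^T\tilde u$. By (8), $|\tilde u_0|\le L^Ce^{-L}(|\tilde u_0|+\|\tilde u\|_B)$. Absorb the first term and use (4).

(b) Applying (8) twice, and using the symmetry of $\tilde G$, we get
$$\|1_D\tilde G1_D\|\le L^C\Big(1+\max_{x,y\in B\cup\{0\}}|\tilde G_{xy}|\Big).$$
By (3) and (5), the event $\mathcal G=\{\|1_D\tilde G1_D\|\le e^{k/2}\}$ has probability at least $1-e^{-ck}$.

By (9), $\zeta_0\tilde G\delta_0=1_\Lambda\varphi-\tilde Gr$. Hence $\tilde G_{00}=(\zeta_0-\xi)/\zeta_0^2$, where $\xi=r^T1_\Lambda\varphi-r^T\tilde Gr$. On $\mathcal G$ we have $|\xi|\le L^Ce^{-L}$ and $|\operatorname{Im}\xi|\le L^Ce^{k/2-2L}$. Therefore
$$\Sigma_0=V_0^*-\xi+O(|\xi|^2),\qquad\operatorname{Im}\Sigma_0\le e^{k-2L}.$$
Integrating $|u_0|^2=|\psi_s|^2/|V_0-\Sigma_0|^2$ across the resonance gives
$$|\tilde u_0|^2\le Ce^{k-2L}\,\mathbb E_0|u_0|^2\quad\text{on }\mathcal G.\tag{10}$$

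Call $x$ *deep* if $k\le L-|x|_\kappa\le k+1$. For such $x$ we have $|\varphi_x|\ge ce^{k-L}$, so $|\tilde G_{0x}|\ge e^{-L}$ on $\mathcal G$. Resampling $V_x$ gives
$$\tilde u_0-\tilde u_0'=(V_x'-V_x)\,\tilde G'_{0x}\,\tilde u_x .$$
Outside an event of probability $e^{-ck}$, three things hold:

- both samples lie in $\mathcal G$;
- both satisfy $\mathbb E_0|u_0|^2\le e^k\,\mathbb E|u_0|^2$, by Markov's inequality;
- $|V'_x-V_x|\ge e^{-3k}$.

Then (10) gives $|\tilde u_x|^2\le Ce^{8k}\,\mathbb E|u_0|^2$.

Every site of $B$ is joined to a deep site by a path in $D$ of length at most $Ck$, on and next to which all densities are at most $Ce^{2k}$. Apply Lemma 3(a) to each step, with $t=e^{16dk}$. A union bound over the polynomially many sites and steps proves (b). ∎

## 4. The Landauer conductivity

**Labels.** Choose $p_0>0$ with $p_0\sum_{y\in D}(1+\|\rho_y\|_\infty)\le q^3\min(1,\min_{[a,b]}\rho)$. Then
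$$\rho=(1-q)\rho_*+p_0\sum_{y\in D}\rho_y+q_\flat\rho_\flat ,$$
where $q/2\le q_\flat\le q$ and $\rho_\flat\le C/q$ is a probability density.

Sample $V$ by first giving each site an independent label in $\{*,\flat\}\cup D$ according to this mixture, and then drawing $V_x$ from the corresponding density. The law of $V$ is unchanged. Sites labelled $*$ are *regular*.

There is a *trap at $z$* if $z+y$ has label $y$ for every $y\in D$. This has probability $p=p_0^{|D|}$, and distinct traps are disjoint. Let $\mathbb E_T$ be the expectation conditioned on a trap at $0$.

**Leads.** Let $0<\theta\le pe^{-2L}$. Put $\Gamma_x=\eta w_x$, where
$$w_x=\begin{cases}1&\text{if there is a trap at }x,\\ e^{-3L/2}&\text{if }x\in z+B\text{ for a trap at }z,\\ pe^{-L}&\text{if }x\text{ is regular},\\ \theta&\text{otherwise.}\end{cases}$$
Thus $\Gamma$ depends only on the labels. Fix $\varepsilon\in(0,1)$. We take $L$ large depending on $\varepsilon$, then $\theta$ small, and we let $\theta^{1/\varepsilon}\le\eta\le\theta$. No constant depends on $\theta$ or $\eta$.

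With $G=(H-E-i\Gamma)^{-1}$, the scattering matrix is
$$S=1+2i\,\Gamma^{1/2}G\,\Gamma^{1/2}=\frac{K_0+i\eta}{K_0-i\eta},\qquad K_0=w^{-1/2}(H-E)w^{-1/2}.$$
It is symmetric and unitary. Let $Y=[X,S]$. By (1), $\|Y\|\le4/(\eta\theta)$. Define
$$\mu_x=\sum_s\Gamma_s(s_1-x_1)^2|G_{xs}|^2,\qquad\nu_x=\sum_s\Gamma_s(s_1-x_1)^2\,n_x(s),$$
where $n_x(s)$ is $n_x$ for the source $s$. The Landauer conductivity is
$$\mathcal E(\eta)=\|Y\|_\tau^2=\mathbb E\sum_ss_1^2|S_{s0}|^2=4\eta\,\mathbb E[w_0\mu_0].$$
Put $M=\mathbb E\mu_0$ and $M_*=\mathbb E[\mu_0;\,0\text{ regular}]$. By translation invariance,
$$\frac{\mathcal E}{4\eta}\ge p\Big(\mathbb E_T\mu_0+e^{-3L/2}\sum_{y\in B}\mathbb E_T\mu_y+e^{-L}M_*\Big).\tag{11}$$

**Lemma 7.**
$$-\mathcal E'(\eta)\le Cq^{-2}p\Big(\mathbb E_T\nu_0+e^{-3L/2}\sum_{y\in B}\mathbb E_T\nu_y+e^{-L}\,\mathbb E[\nu_0;\,0\text{ regular}]\Big)+8\theta M .$$

*Proof.* We have $\eta\,\partial_\eta S=(S^2-1)/2$, so $\eta\,\partial_\eta Y=(YS+SY)/2$. Unitarity gives $Y^*=S^*YS^*$. By cyclicity of $\tau$ and symmetry of $S$,
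$$-\eta\mathcal E'=-2\operatorname{Re}\tau(YS^*Y)=2\,\mathbb E\operatorname{Re}\Phi,\qquad\Phi=(XS\delta_0)^T\,\bar S\,(XS\delta_0).$$
We always have $|\Phi|\le4\Gamma_0\mu_0$. We use this bound in the last case of the definition of $w_0$.

In the other three cases, $V_0$ has conditional density $\rho_*$. Apply (2) at $x=0$, and put $z=\Gamma^{1/2}\psi$, $\gamma=\operatorname{Im}\Sigma_0$ and $\zeta=g/\bar g$. Since $2ig=(\zeta-1)/\gamma$,
$$S=S^\circ+\zeta\,zz^T/\gamma ,$$
where $S^\circ$ is independent of $V_0$. It is a contraction, being the mean of the two unitaries obtained at $\zeta=\pm i$.

Using $XS\delta_0=2ig\,\Gamma_0^{1/2}Xz$ and $g^2\bar\zeta=|g|^2$, we obtain
$$\Phi=-4\Gamma_0\,g^2\,(Xz)^T\overline{S^\circ}(Xz)-\frac{4\Gamma_0|g|^2}{\gamma}\,\langle z,Xz\rangle^2 .$$
The second term is nonpositive. Hence $\mathbb E_0\operatorname{Re}\Phi\le4\Gamma_0\|Xz\|^2\,|\mathbb E_0g^2|$.

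Finally, $|\mathbb E_0g^2|\le Cq^{-2}|\Sigma_0+i|^{-2}$. This is immediate for large $|\Sigma_0|$, and follows from two integrations by parts for bounded $\Sigma_0$. Since $\nu_0=\|Xz\|^2|\Sigma_0+i|^{-2}$, the lemma follows. ∎

## 5. Bounding the errors

**Proposition 8.** *With the parameters chosen as above:*

1. $\mathbb E_T\nu_0\le L^Ce^{-2L}\sum_{y\in B}\mathbb E_T\mu_y+C_L$.
2. $\sum_{y\in B}\mathbb E_T\nu_y\le L^CM_*+C_L$.
3. $\mathbb E[\nu_0;\,0\text{ regular}]\le e^{Ck^2}\,\mathbb E_T\mu_0+Cq^3L^{5d}M_*+C_L\eta M+C_L$.
4. $M\le\theta^{-1/2}(M_*+1)$.

*Proof.* Take two cubes of side $O(L)$. The cube $Q_1$ contains the 8-neighbourhood of $D_1$. The cube $Q_2$ contains every translate of $D$ that meets $Q_1$. For a function $F$ of the source, put
$$\langle F\rangle=\sum_{s\notin Q_2}\Gamma_s\,s_1^2\,F(s).$$
These weights depend only on the labels outside $Q_1$.

Let $x\in Q_2$. By (1), each of $\mu_x$ and $\langle|u_x|^2\rangle$ is at most twice the other plus $CL^2\operatorname{Im}G_{xx}$. By (3), the same holds for $\nu_x$ and $\langle n_x\rangle$. By (5), $\mathbb E\operatorname{Im}G_{xx}\le C$. For parts 1–3 we may therefore fix a source $s\notin Q_2$ and sum over $s$ afterwards, at the cost of an additive $C_L$.

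For $A\subset Q_1$, the *regular copy on $A$* is obtained by relabelling all of $A$ as regular and drawing fresh potentials there. Its law is the original law conditioned on an event of probability at least $1/2$. So its solution $u'$ satisfies
$$\mathbb E\langle|u'_y|^2\rangle\le4M_*+C_L\quad(y\in A),\qquad\mathbb E\langle|u'_y|^2\rangle\le4M+C_L\quad(y\in Q_2).\tag{12}$$

**Part 1** is Lemma 6(a).

**Part 2.** Ground $y\in B$ in a medium with a trap at $0$, and compare it with the regular copy on $D$. No other trap meets $D$ in either medium, so they agree outside $D$. Lemma 5 gives
$$n_y\le C(1+\|\tilde G\delta_y\|_B^2)\,\|u'\|_B^2 .$$
Given the variables outside $D$, the two factors are independent. By (3) and (5), the first has mean at most $C|B|$. Now apply (12).

**Part 3.** Throughout, $0$ is regular and tildes refer to grounding $0$. Let $\mathcal L$ be the event that $Q_1$ contains a label from $D$, or at least four labels $\flat$.

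*On $\mathcal L$*, compare with the regular copy on $Q_1$. Outside $Q_1$, passing to this copy can only lower $\Gamma$, and only inside $Q_2$. The resolvent identity and the bound $\sum_y\Gamma_y|\tilde G_{0y}|^2\le1$ give
$$n_0\le C(1+\|\tilde G\delta_0\|_{Q_1}^2)\,\|u'\|_{Q_1}^2+C\eta\,\|u'\|_{Q_2}^2 .$$
Condition on the variables outside $Q_1$. For $y\in Q_1\setminus\{0\}$, (3) and (5) give
$$\mathbb E\big[1_{\mathcal L}|\tilde G_{0y}|^2\big]\le\pi\,\mathbb E\big[1_{\mathcal L}\|\rho_{\mathrm{label}(y)}\|_\infty\big]\le C(q|Q_1|)^3 .$$
Indeed, labels from $D$ at $y$ contribute at most $\pi q^3$. For the other two labels, probability times density is at most $\|\rho\|_\infty$, and $\mathcal L$ requires a label from $D$ or three labels $\flat$ elsewhere.

Also $\mathbb P(\mathcal L)\le C(q|Q_1|)^3$. By (12), the event $\mathcal L$ contributes at most $Cq^3L^{5d}M_*+C_L\eta M+C_L$.

*On $\mathcal L^c$*, let $\mathcal F$ be generated by all variables outside $D_1$. Plant a trap at $0$ by relabelling $D$ and drawing fresh potentials there. Denote the resulting solution by $u^{\rm tr}$, and put $T=\mathbb E[\,|u_0^{\rm tr}|^2\mid\mathcal F]$. On $\mathcal L^c$, planting does not change the medium outside $D$. Lemma 5, applied to the two grounded media, gives
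$$n_0\le C(1+\|\tilde G\delta_0\|_B^2)\,\|\tilde u^{\rm tr}\|_B^2 .$$

On $\mathcal L^c$, all original densities in $D_1$ are at most $C/q$. By (3), (5) and Markov's inequality, the first factor exceeds $e^k$ with conditional probability at most $L^Ce^{-k}$. For the second factor, apply Lemma 6(b) with the labels fixed, and then Markov's inequality over the labels in $D_1\setminus D$. It follows that the event
$$\mathcal B=\mathcal L^c\cap\{0\text{ regular}\}\cap\{n_0>e^{Ck^2}T\}$$
satisfies $\mathbb P(\mathcal B\mid\mathcal F)\le e^{-ck}$. The part of $\mathcal L^c$ outside $\mathcal B$ gives the first term in part 3.

On $\mathcal B$, use Lemma 3(b) with the regular copy on $A=D_1$, which is conditionally independent of $\mathcal B$ given $\mathcal F$. Together with (4), this gives
$$\mathbb E[n_01_{\mathcal B}\mid\mathcal F]\le C\ell\,\mathbb E\big[\|u\|_{D_1}^21_{\mathcal L^c}\mid\mathcal F\big]+C\ell^{-1}e^{-ck}\,\mathbb E\big[\|u'\|_{D_1}^2\mid\mathcal F\big].$$
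On $\mathcal L^c$, at most three sites of $Q_1$ are not regular. At most three iterations of (6) therefore give
$$\|u\|_{D_1}^2\le C\sum_{y\in Q_1\text{ regular}}|u_y|^2.$$
With $\ell=e^{-ck/2}$, the event $\mathcal B$ contributes at most $L^Ce^{-ck/2}M_*+C_L$. This proves part 3.

**Part 4.** Consider the $\ell^2$-valued function $Z_x=(\Gamma_s^{1/2}s_1G_{xs})_s$. It satisfies
$$\|Z_0\|^2=\mu_0,\qquad\mathbb E[\|Z_y\|^2;\,y\text{ regular}]\le2M_*+C|y|^2.$$
By (6), $\|Z_x\|\le C\sum_{e\in\mathcal C}\|Z_{x+e}\|+|x|+1$.

There are at most $(2d)^n$ paths from $0$ with $n$ steps in $\mathcal C$, and none of them revisits a site. So, outside an event of probability $(2dq)^n$, each of them meets a regular site. In that case, iterating until the first regular site gives
$$\mu_0\le C^n\Big(1+\sum_{|y|\le2n,\ y\text{ regular}}\|Z_y\|^2\Big).$$
On the exceptional event, use $\mu_0\le\|Y\|^2/(4\Gamma_0)\le4\theta^{-6/\varepsilon}$. Thus
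$$M\le C^n(M_*+1)+4(2dq)^n\theta^{-6/\varepsilon}.$$
Take $n=\lfloor c\log(1/\theta)\rfloor$, with $c$ so small that $C^n\le\theta^{-1/4}$. This $c$ is independent of $L$. If $L$ is large in terms of $\varepsilon$, then $q$ is small enough that the last term is at most 1. ∎

## 6. Proof of Theorem 1

**(a)** Insert Proposition 8 into Lemma 7 and compare with (11). Using $\eta\le\theta$, we obtain
$$-\eta\mathcal E'\le\Big(L^Ce^{-L/2}+L^Ce^{CL^{2/3}-L}+CqL^{5d}+C_L\theta^{1/2}\Big)\mathcal E+C_L\eta .$$
Since $qL^{5d}=L^{-d}$, the bracket is at most $\varepsilon$ when $L$ is large and then $\theta$ is small. Hence $(\eta^\varepsilon\mathcal E)'\ge-C_L$ on $[\theta^{1/\varepsilon},\theta]$. Since $\mathcal E(\theta)\le16\theta^{-4}$,
$$\mathcal E(\eta)\le C_L\theta^{-5}\qquad\text{at }\eta=\theta^{1/\varepsilon}.$$

It remains to remove the weights. Let $G_1=(H-E-i\eta)^{-1}$. The resolvent identity and $[X,G]=G[H,X]G$ give
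$$[X,G_1]=\big(1+i\eta G_1(1-w)\big)\,[X,G]\,\big(1+i\eta(1-w)G_1\big).$$
Both outer factors have norm at most 2, and $w\ge\theta$. Therefore
$$\eta^2\|[X,G_1]\|_\tau^2\le4\theta^{-2}\mathcal E(\eta)\le C_L\eta^{-7\varepsilon}.$$
Every sufficiently small $\eta$ arises in this way, and the constants are locally uniform in $E$. For $\eta$ bounded below the claim is trivial. Compactness of $I$ and a renaming of $\varepsilon$ prove (a).

**(b)** Almost surely the spectrum is $[a-2d,b+2d]$. We use dynamical localization at the spectral edges, which holds at every disorder ([ASFH]; see also [St]). It states that there is a neighbourhood $J$ of the two endpoints with
$$\mathbb E\sup_{\|f\|_\infty\le1}\big|\big(f(H)1_J(H)\big)(x,0)\big|\le Ce^{-c|x|}.$$
Choose $\chi\in C_c^\infty((a-2d,b+2d))$, with $0\le\chi\le1$, equal to 1 on the spectrum outside $J$. Then $\|[X,e^{-itH}(1-\chi)(H)]\|_\tau$ is bounded in $t$. By Plancherel's theorem,
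$$2\pi\int_0^\infty e^{-2\eta t}\|[X,e^{-itH}\chi(H)]\|_\tau^2\,dt=\int\|[X,\chi(H)(H-E-i\eta)^{-1}]\|_\tau^2\,dE .$$

Recall that $\|[X,f(H)]\|\le C\int|t\hat f(t)|\,dt$. On a compact neighbourhood of $\operatorname{supp}\chi$ inside $(a-2d,b+2d)$, part (a) and the Leibniz rule bound the right-hand integrand by $C\eta^{-2-\varepsilon}$. Elsewhere it is at most $C/(1+E^2)$. Hence
$$\int_0^\infty e^{-2\eta t}R(t)\,dt\le C\eta^{-2-\varepsilon}.$$
By the Leibniz rule and the unitary invariance of $\|\cdot\|_\tau$, the function $R^{1/2}$ is subadditive. Taking $\eta=1/t$, we conclude that
$$R(t)\le\frac4t\int_0^tR(t')\,dt'\le Ct^{1+\varepsilon}.$$

For the almost sure bound, let $v(t)=e^{itH}Xe^{-itH}\delta_0$. Then $\|v'(t)\|\le2$ and $\mathbb E\|v(t)-v(t')\|^2=R(t-t')/d$. Dyadic chaining gives
$$\Big(\mathbb E\sup_{0\le t\le2^n}\|v(t)\|^2\Big)^{1/2}\le2+\sum_{j=0}^n\big(2^{n-j}R(2^j)\big)^{1/2}\le C\,2^{n(1+\varepsilon)/2}.$$
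By Borel–Cantelli, $\|v(t)\|^2=O(t^{1+2\varepsilon})$ almost surely. The other coordinates are treated identically. ∎

## 7. Proof of Theorem 2

Let $A=i[H,X]$, $A(t)=e^{itH}Ae^{-itH}$ and $A_T=T^{-1}\int_0^TA(t)\,dt$. Then $R(T)/T^2=d\,\|A_T\|_\tau^2$.

By von Neumann's ergodic theorem, $A_T$ converges in $\|\cdot\|_\tau$ to the *same* limit $Q$ as $T\to+\infty$ and as $T\to-\infty$. Moreover, $\|Q\|_\tau^2=\tau(QA)$. Since $\|A_T\|\le2$, both convergences hold strongly, almost surely, along a deterministic sequence $\pm T_n$.

Thus $Q$ is bounded, self-adjoint and covariant, and it commutes with $H$. Since $\overline{A_T}=-A_{-T}$, its matrix entries are purely imaginary. We show that $Q=0$.

**The absolutely continuous part.** Resample $V_0$. For almost every $H$, this produces some $H'=H+\lambda1_{\{0\}}$, with $\lambda\ne0$, whose forward and backward averages also converge to a common limit $Q'$.

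We use rank-one scattering theory [Y, Chapter 6]. The wave operators
$$W_\pm=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH'}e^{-itH}P_{\rm ac}(H)$$
exist and are complete. In the spectral representation of $H$, the operator $W_+^*W_-$ has fibres
$$1-\frac{2\pi i\lambda}{1+\lambda(H-E-i0)^{-1}(0,0)}\,|\phi(E)\rangle\langle\phi(E)|,$$
where $\phi(E)$ is the fibre of $P_{\rm ac}\delta_0$. The scalar coefficient is finite and nonzero for almost every $E$.

The operator $A$ is the same for $H$ and $H'$. So for $f,f'$ in the absolutely continuous subspace of $H$,
$$\langle W_\pm f,e^{itH'}Ae^{-itH'}W_\pm f'\rangle-\langle f,A(t)f'\rangle\to0\qquad(t\to\pm\infty).$$
Averaging gives $W_\pm^*Q'W_\pm=QP_{\rm ac}$ for both signs. Hence $Q$ commutes with $W_+^*W_-$, and its fibres commute with $|\phi(E)\rangle\langle\phi(E)|$.

It follows that $QP_{\rm ac}\delta_0=\beta(H)P_{\rm ac}\delta_0$ for a bounded real function $\beta$. The left side is purely imaginary and the right side is real, so both vanish. By covariance, $QP_{\rm ac}=0$.

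**The singular part.** Let $\Pi=1_{\{x_1\ge1\}}$. The current through a hyperplane is $J=i[H,\Pi]$. It is a direct sum, over the bonds crossing the hyperplane, of $2\times2$ blocks with eigenvalues $\pm1$.

On operators covariant under translations parallel to the hyperplane, use the semifinite trace
$$\mathcal T(F)=\mathbb E\sum_{n\in\mathbb Z}F(ne_1,ne_1),$$
with trace norm $\|\cdot\|_1$. Since $A$ is the sum of the translates of $J$ along $e_1$, we have $\tau(QA)=\mathcal T(QJ)$.

Take a real $f\in C_c^\infty(\mathbb R)$ with $\int f^2=1$, and put
$$F_E=\eta^{-1/2}f\big((H-E)/\eta\big)P_{\rm sing},\qquad r_x=\|F_E\delta_x\|^2 .$$
Since $Q=QP_{\rm sing}$ commutes with $H$,
$$\|Q\|_\tau^2=\int\mathcal T(QF_EJF_E)\,dE .$$
Writing $J=i[H-E,\Pi]$ shows that $\|F_EJF_E\|\le C$, uniformly in $\eta$.

Let $Z$ project onto the endpoints of those crossing bonds that have an endpoint with $r_x>1$. Then $Z$ commutes with $J$. The support projection $P$ of $F_EJZF_E$ satisfies
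$$\mathcal T(P)\le\mathcal T(Z)\le4\,\mathbb P(r_0>1).$$
Also $\|F_EJ(1-Z)F_E\|_1\le2\,\mathbb E[r_0;\,r_0\le1]$. Splitting by $P$ gives
$$\|F_EJF_E\|_1\le C\,\mathcal T(P)+\|F_EJ(1-Z)F_E\|_1\le C\,\mathbb E\min(1,r_0).$$

A singular measure has derivative zero almost everywhere, so $r_0\to0$ as $\eta\to0$ for almost every $E$. For $\eta\le1$, only a fixed bounded set of energies contributes. Dominated convergence gives $Q=0$. ∎
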